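\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\def\CC{\mathbb{C}}
\def\GG{\mathbb{G}}
\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\frB{\mathfrak{B}}
\def\frL{\mathfrak{L}}
\def\frT{\mathfrak{T}}
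\def\frX{\mathfrak{X}}
\def\frY{\mathfrak{Y}}
\def\frZ{\mathfrak{Z}}
\def\sD{\mathsf{D}}
\def\sN{\mathsf{N}}
\def\sP{\mathsf{P}}
\def\sV{\mathsf{V}}
\def\bp{\mathbf{p}}

\newcommand{\Sh}{\mathit{Sh}}
\newcommand{\ISh}{\mathbf{Sh}}
\newcommand{\ssupp}{\mathit{ss}}
\newcommand{\irr}{\mathit{irr}}
\newcommand{\neck}{\mathit{neck}}
\newcommand{\thick}{\mathit{thick}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Higgs}{Higgs}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\pr}{pr}
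\DeclareMathOperator*{\colim}{colim}

\title{Nearby cycles and tamely ramified Betti geometric Langlands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the tamely ramified Betti geometric Langlands conjecture over the locus of irreducible local systems, for every semisimple group, every marked curve, and arbitrary local monodromy. The proof starts from the unramified equivalence for the smoothing of a nodal curve. Its main step shows that, away from reducible local systems, the composite of nearby cycles with their left adjoint is an affine Hecke operator at the nodes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The geometric Langlands conjecture for an unmarked complex curve is now a theorem~\cite{GLC}, including the Betti form proposed by Ben-Zvi--Nadler~\cite{BN}. With tame ramification, the local theory is due to Bezrukavnikov~\cite{Be} and Dhillon--Taylor~\cite{DT1, DT2}, but much less is known globally. There are results for rank one groups on the projective line with three or four marked points~\cite{Ar, NY2}, constructions of individual Hecke eigensheaves~\cite{Dr, He, Fa, OA}, and first steps towards a de Rham proof at Iwahori level~\cite{Nam}.

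The work closest to ours is that of Nadler--Yun~\cite{NY3}, for which the criterion of~\cite{N} was devised. They degenerate a smooth curve to a nodal one, and use the left adjoint to nearby cycles to glue the automorphic categories of the components. What is missing is control of the composite of nearby cycles with this left adjoint. We show that over irreducible local systems the composite is local at the nodes. This lets us run their program backwards, and deduce the correspondence for the components from the correspondence for the smooth curve.

We now state the results, outline the argument, and give some applications.

\subsection{Main result}

Let $G$ be a connected complex semisimple group, with Borel subgroup $B=TN$, Weyl group $W$ and dual group $G^\vee$. Let $C$ be a smooth connected projective complex curve, $S\subset C$ a nonempty finite subset, and $\Sigma=C\setminus S$.

Let $\Bun_{G,N}(C,S)$ be the moduli of $G$-bundles with $N$-reductions along $S$. The automorphic category
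$$
\cA(C,S)=\Sh_\cN(\Bun_{G,N}(C,S))
$$
consists of all complexes of sheaves of $\CC$-vector spaces with singular support in the global nilpotent cone. Let $\Loc(\Sigma)$ be the moduli of $G^\vee$-local systems on $\Sigma$, and $\Loc(C,S)$ the moduli of such local systems with $B^\vee$-reductions near $S$. The conjecture of~\cite{BN}, in the form recalled in~\cite[\S1.2]{N}, predicts an equivalence of $\QCoh(\Loc(C,S))$-module categories between $\IndCoh_\cN(\Loc(C,S))$ and $\cA(C,S)$.

A local system on $\Sigma$ is {\em irreducible} if it has no reduction to a proper parabolic subgroup. We use the superscript $\irr$ for the corresponding open substacks and for the localizations of categories to them. The stack $\Loc(C,S)^\irr$ is smooth, so ind-coherent and quasi-coherent sheaves on it agree.

\begin{theorem}\label{thm:main}
There is an equivalence of $\QCoh(\Loc(C,S))$-module categories
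$$
\QCoh(\Loc(C,S)^\irr)\simeq \cA(C,S)^\irr .
$$
\end{theorem}

There is no condition on the local monodromy. In particular it may be unipotent, of any Jordan type.

To prove the theorem, we attach to $C_-=C$ a second curve $C_+$ along $S$, and smooth the nodes to obtain a curve $X_t$. Nearby cycles give a functor
$$
\Psi:\Sh_\cN(\Bun_G(X_t))\longrightarrow \cA(C_-,S)\otimes\cA(C_+,S)
$$
with a left adjoint $\Psi^L$. Let $\cH$ be the universal monodromic affine Hecke category. The following is a short form of Theorem~\ref{thm:local}.

\begin{theorem}\label{thm:intro local}
On $\cA(C_-,S)^\irr\otimes\cA(C_+,S)^\irr$, the functor $\Psi\Psi^L$ is convolution with an object of $\cH^{\otimes S}\otimes\cH^{\otimes S}$.
\end{theorem}

Here is the idea. One computes $\Psi^L$ with Beilinson's spectral projector~\cite{AGKRRV}, which is a colimit of Hecke operators on $X_t$. Nearby cycles do not commute with colimits in general, but they commute with this one because it is algebraic. Hecke operators away from the vanishing cycles then contribute nothing new. Those near the vanishing cycles specialize to operators at the nodes, up to an error caused by the non-separatedness of the moduli of bundles. The error is built from Eisenstein series, so it disappears over the irreducible locus.

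We never compute the operator at the nodes. Its existence forces the Iwahori--Whittaker part of $\cA(C,S)^\irr$ to be modules over an Azumaya algebra, and a microstalk calculation shows that this algebra splits on $\Loc(C,S)^\irr$.

\begin{remark}
Specializing the kernel of the spectral projector is an idea of Gaitsgory--Raskin~\cite{GR}, who use it for smooth families in mixed characteristic. Our compactification of the diagonal is a variant of the Drinfeld--Lafforgue--Vinberg compactification~\cite{Sch}. We rely essentially on~\cite{GLC}, on~\cite{DT1, DT2}, and on the local constancy theorem of F{\ae}rgeman--Kj{\ae}rsgaard~\cite{FK}. These inputs are stated in \S\ref{s:inputs}.
\end{remark}

\begin{remark}
We prove nothing about the reducible locus, and we do not prove the gluing conjecture of~\cite{NY3}. The equivalence of Theorem~\ref{thm:main} respects the spherical Hecke operators on $\Sigma$ and the Wakimoto operators at $S$. The proof matches the two sides as modules for the whole affine Hecke category only \'etale locally on $\Loc(\Sigma)^\irr$.
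\end{remark}

\subsection{Applications}

The left side of Theorem~\ref{thm:main} depends only on the topology of $(C,S)$, so the same is true of $\cA(C,S)^\irr$. Taking fibers gives the Betti form of the description of tame eigensheaves predicted in~\cite{Fr}.

\begin{cor}
Let $\sigma$ be an irreducible local system on $\Sigma$, with monodromy $g_x$ around $x\in S$. Its category of Hecke eigensheaves $\cA(C,S)\otimes_{\QCoh(\Loc(\Sigma))}\Vect$ is equivalent to quasi-coherent sheaves on the product of the derived Grothendieck--Springer fibers of the $g_x$. Once $B^\vee$-reductions near $S$ are also fixed, the category of eigensheaves is $\Vect$.
\end{cor}

A point $\chi\in(T^\vee)^S$ defines a twisting for sheaves on the moduli $\Bun_{G,B}(C,S)$ of parabolic bundles, and a derived fiber $\Loc(C,S)_\chi$ of the map $\Loc(C,S)\to(T^\vee)^S$. Call $\chi$ {\em non-resonant} if no product $\prod_x w_x(\chi_x)$, with $w_x\in W$, lies in the derived group of a proper standard Levi subgroup of $G^\vee$. This is a dense open condition, and it forces every point of $\Loc(C,S)_\chi$ to be irreducible. Specializing the theorem at $\chi$ gives the following.

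\begin{cor}
For every $\chi$, including $\chi=1$, there is an equivalence
$$
\QCoh(\Loc(C,S)_\chi^\irr)\simeq\Sh_{\cN,\chi}(\Bun_{G,B}(C,S))^\irr .
$$
For non-resonant $\chi$, the superscripts may be removed from both sides.
\end{cor}

\section{Preliminaries}

\subsection{Sheaves}

The coefficient field is $k=\CC$. All categories are $k$-linear and stable, and all functors are derived. We write $\Sh(Y)$ for all complexes of sheaves on $Y$. Weakly constructible complexes may have infinite-dimensional stalks.

We use the following standard facts about sheaves with singular support in a closed conic algebraic Lagrangian; see~\cite{KS} and~\cite[App.~G]{AGKRRV}. They are closed under limits and colimits, and on each chart they are weakly constructible for one algebraic stratification. They carry the perverse $t$-structure. Microstalks at smooth points of the Lagrangian are jointly conservative, are corepresented by compact objects, and are $t$-exact after a shift, which we always make. For a product Lagrangian, the category is the tensor product of those of the factors.

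\subsubsection{Ind-sheaves}
For a semialgebraic space $Y$, let $\ISh(Y)$ be the ind-completion of the bounded semialgebraically constructible complexes with finite-dimensional stalks (compare~\cite{KS2}). The usual operations, including nearby cycles, extend to $\ISh$ so as to preserve colimits. For stacks we define $\ISh$ by smooth descent, and push forward only along representable maps.

A complex that is weakly constructible for a finite triangulation is a filtered colimit of constructible complexes for the same triangulation. This embeds weakly constructible complexes fully faithfully in $\ISh(Y)$, compatibly with the operations. The embedding does not preserve colimits in general, but it does in the following case.

\begin{lemma}\label{l:colim}
Let $O$ be a semialgebraic open subset of a complex variety $Y$, and let $\cF_0\to\cF_1\to\cdots$ have colimit $\cF$ in $\Sh(O)$. Suppose that each $\cF_m$, and also $\cF$, is weakly constructible for the restriction of some complex algebraic stratification of $Y$. Then $\cF$ is also the colimit in $\ISh(O)$.
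\end{lemma}

\begin{proof}
Passing to cones, assume $\cF=0$. We must show $\colim H^*(O',\cF_m)=0$ for all semialgebraic open $O'\subset O$. Since $O'$ has finite cohomological dimension, we may assume the $\cF_m$ lie in degree zero. A class is represented by a \v Cech cocycle for a finite semialgebraic cover. So it suffices to show that any section $s$ over any $O'$ dies at a finite stage.

The supports $Z_m\subset O'$ of the images of $s$ are closed and decreasing, with empty intersection. Their Zariski closures stabilize to some $Z$. Suppose $Z$ is nonempty, and let $Z^\circ\subset Z$ be a nonempty smooth irreducible Zariski open subset. The manifold $O'\cap Z^\circ$ has finitely many components. On it, $\cF_m$ is locally constant off a proper subvariety, and this subvariety disconnects no component. Since $Z_m$ is Zariski dense in $Z$, it contains an entire component. Hence some component lies in every $Z_m$, a contradiction.
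\end{proof}

\subsubsection{Hyperbolic restriction}
Let $\GG_m$ act on a vector space $V^+\oplus V^0\oplus V^-$, with positive, zero and negative weights on the three summands. Let $i:V^0\to V^+\oplus V^0$ and $p:V^+\oplus V^0\to V^+\oplus V^0\oplus V^-$ be the inclusions.

\begin{lemma}\label{l:hyp}
Let $\cF$ be a sheaf near the origin whose singular support is conormal to the orbits. If $(v,\xi)\in\ssupp(i^*p^!\cF)$, then $((0,v,0),(0,\xi,0))\in\ssupp(\cF)$.
\end{lemma}

\begin{proof}
Choose norms for which the weight spaces are orthogonal, and set $K=\{|v^+|<\epsilon,\ |v^-|\le\delta\}$. With $\pr$ the projection to $V^0$, we have
$$
i^*p^!\cF\simeq\colim_{\epsilon\to0}\ \lim_{\delta\to0}\ \pr_*\cH om(k_K,\cF).
$$
Covectors in $\ssupp(k_K)$ have the form $a\,d|v^+|^2-b\,d|v^-|^2$ with $a,b\ge0$. A nonzero one is positive on the generator of $\mathbb R_{>0}\subset\GG_m$, whereas $\ssupp(\cF)$ and covectors pulled back from $V^0$ vanish on it. By~\cite[5.4.4, 5.4.14]{KS}, each term of the displayed system thus has singular support among those $(v,\xi)$ for which $((v^+,v,v^-),(0,\xi,0))\in\ssupp(\cF)$ with $|v^+|\le\epsilon$, $|v^-|\le\delta$. Such bounds pass to limits and colimits, and $\ssupp(\cF)$ is closed.
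\end{proof}

\subsection{Automorphic categories}\label{s:inputs}

We state the known results that we use. Set
$$
\pi:\wt\frY=(B^\vee/B^\vee)^S\longrightarrow\frY=(G^\vee/G^\vee)^S,
\qquad\text{so that}\quad \Loc(C,S)=\Loc(\Sigma)\times_\frY\wt\frY .
$$

\subsubsection{Spectral action}\label{in:action}
Here $G$ may be reductive and $S$ may be empty. For $V\in\Rep((G^\vee)^J)$, the Hecke functor $H_V$ takes nilpotent sheaves to families of nilpotent sheaves that are locally constant along $\Sigma^J$. These functors define an action of $\QCoh(\Loc(\Sigma))$~\cite{NY1}.

Conversely, for $S$ empty, any sheaf whose Hecke transforms are locally constant along $C$ is nilpotent~\cite[\S18.1]{AGKRRV}. For semisimple $G$ it is enough to test one faithful $V$, since its tensor powers contain every irreducible representation.

\subsubsection{Local correspondence}\label{in:local}
The category $\cH$ of monodromic sheaves on the double quotient of the loop group by the pro-unipotent Iwahori subgroup acts on $\cA(C,S)$ at each $x\in S$. By~\cite{DT1, DT2}, there is a monoidal equivalence
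$$
\cH\simeq\IndCoh(\St),\qquad \St=B^\vee/B^\vee\times_{G^\vee/G^\vee}B^\vee/B^\vee .
$$
It matches torus monodromy with functions on $T^\vee$. It matches the big tilting sheaf of the finite Hecke category with $\cO_{\St}$, so convolution with $\cO_{\St}$ is $t$-exact. It is linear over $\QCoh(G^\vee/G^\vee)$, which acts on $\cH$ through the central sheaves $Z_V$ of~\cite{Ga}.

On $\cA(C,S)$, the central action at $x$ agrees with the spectral action of a punctured disk around $x$ (see~\cite[\S6]{Ta}). Indeed, the former is obtained from spherical Hecke kernels by taking nearby cycles as their points tend to $x$. Convolution with a monodromic sheaf commutes with these nearby cycles, and for a nilpotent sheaf the result is already locally constant in the points. Thus $\cH^{\otimes S}\otimes_{\QCoh(\frY)}\QCoh(\Loc(\Sigma))$ acts on $\cA(C,S)$, and in particular so does $\QCoh(\Loc(C,S))$.

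\subsubsection{Unramified correspondence}\label{in:glc}
For a smooth projective curve $X$ of genus at least two, there is an equivalence $\IndCoh_\cN(\Loc(X))\simeq\Sh_\cN(\Bun_G(X))$, linear over $\QCoh(\Loc(X))$ and Whittaker normalized~\cite{GLC}. For irreducible $\sigma$, let $\cF_\sigma$ be the image of the direct image of $k$ from the point $\sigma$. After a fixed shift, $\cF_\sigma$ is constructible and perverse, and its microstalk at the Kostant point is a line~\cite{FR, NT}.

The same then holds for the microstalk at any nilpotent Higgs bundle that is everywhere regular. Indeed, the components of this locus are permuted transitively by torsors for the center of $G$. These act by $\QCoh(\Loc(X))$-linear equivalences, and so preserve $\cF_\sigma$ up to isomorphism.

\subsubsection{Families}\label{in:family}
For a family of smooth projective curves, the total space of the moduli of bundles carries the universal nilpotent cone~\cite{NY3, NY4}. It is a closed conic algebraic Lagrangian, non-characteristic over the base, which projects onto the nilpotent cones of the fibers. We call sheaves with singular support in it {\em horizontal}. Their Hecke transforms are horizontal and locally constant along the curve. Over a contractible base, restriction of horizontal sheaves to a fiber is an equivalence onto nilpotent sheaves~\cite{FK}.

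In~\cite{FK} the derived group is assumed simply connected. To remove this, choose a central extension $G'$ of $G$ by a torus $T'$ with this property. The \v Cech nerve of the smooth surjection $\Bun_{G'}\to\Bun_G$ has terms $\Bun_{G'\times (T')^j}$, and the assertion follows by descent.

\subsection{The irreducible locus}

Write $\frL=\Loc(\Sigma)^\irr$ and $\cA=\cA(C,S)$. Call a function $f$ on $\Loc(\Sigma)$ {\em admissible} if it vanishes on reducible local systems. Irreducible representations have closed orbits and finite stabilizers. So $\frL$ is covered by the open substacks $\frL_f=\{f\ne0\}=R_f/G^\vee$, for admissible $f$, where $R_f$ is a smooth affine variety. The map $\frL\to\frY$ is smooth, since its obstruction space is dual to $H^0(\Sigma,\mathrm{ad}\,\sigma)=0$.

The localization $\cA_f$ is the full subcategory of $\cA$ on which $f$ is invertible. It inherits the perverse $t$-structure.

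\begin{lemma}\label{l:temp}
The actions of $\cH$ on $\cA^\irr$ factor through $\IndCoh(\St)\to\QCoh(\St)$. Hence there is a $\QCoh(\frL)$-module category $\cC$ with an equivalence
$$
\cA^\irr\simeq\QCoh(\wt\frY)\otimes_{\QCoh(\frY)}\cC
$$
that respects the spectral and affine Hecke actions.
\end{lemma}

\begin{proof}
The second assertion follows from the first and the Morita equivalence~\cite{BFN} between $\QCoh(\wt\frY\times_\frY\wt\frY)$ and $\QCoh(\frY)$, valid since $\pi$ is a proper surjection of smooth stacks.

Perfect complexes form a two-sided ideal in coherent complexes on $\St$, so convolution with them kills the kernel of $\IndCoh(\St)\to\QCoh(\St)$. It therefore suffices to show that $\cA_f$ is generated by objects $\cK*\cF$ with $\cK$ perfect.

The closed embedding $\iota$ of $\St$ in the smooth stack $B^\vee/B^\vee\times_{BG^\vee}B^\vee/B^\vee$ is a base change of $BG^\vee\to G^\vee/G^\vee$. Let $\mathbf 1$ be the monoidal unit. Then $\iota^*\iota_*\mathbf 1$ is perfect, and the cone $\cQ$ of $\iota^*\iota_*\mathbf 1\to\mathbf 1$ is an iterated extension of the objects $\wedge^i(\mathfrak g^\vee)^*\otimes\mathbf 1[i+1]$ for $i\ge1$. So $\mathbf 1\to\cQ^{*j}$ has perfect fiber, and $\cQ^{*j}$ is an iterated extension of objects $Z_V[i]$ with $i\ge2j$.

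Choose a representation $V_0$ that contains every irreducible representation of every stabilizer in $\frL_f$. Every vector bundle on $\frL_f$ is then a summand of a sum of copies of $V_0\otimes\cO$. So the perverse amplitude of $Z_V*-$ on $\cA_f$ is bounded independently of $V$. For $\cF\in\cA_f$ bounded above, it follows that $\colim_j\cQ^{*j}*\cF=0$. Such $\cF$ generate $\cA_f$, since they include the localizations of the objects that corepresent microstalks.
\end{proof}

We write $\pi^*:\cC\to\cA^\irr$ for the evident functor. It is conservative, with left adjoint $\pi_\sharp$ and right adjoint $\pi_*$. The composite $\pi^*\pi_*$ is convolution with $\cO_{\St}$ at each point of $S$, so it is $t$-exact.

\section{Nearby cycles}

\subsection{The degeneration}\label{s:degen}

Let $(C_-,S)$ and $(C_+,S)$ be marked curves such that $\Sigma_\pm=C_\pm\setminus S$ have negative Euler characteristic, and write $\cA_\pm=\cA(C_\pm,S)$. We follow~\cite{So, NY3}.

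Fix a large even integer $n$. Choose a family of twisted curves $\frX\to D$ over a smooth curve with local coordinate $t$, smooth for $t\ne0$, which near each node has the form
$$
[\{uv=t\}/\mu_n],\qquad \zeta\cdot(u,v)=(\zeta u,\zeta^{-1}v).
$$
We require the special fiber to be $X_-\cup X_+$, where $X_\pm$ is the $n$th root stack of $C_\pm$ along $S$. Here $u$ is the coordinate on $X_-$. We write $X\to D$ for the coarse family, with coordinates $z=u^n$, $w=v^n$.

The homomorphism $\eta:\mu_n\to T$, $\eta(\zeta)=2\rho^\vee(\zeta^{1-n/2})$, has centralizer $T$ in $G$. Let $\frB\to D$ be the smooth stack of $G$-bundles on the fibers that have type $\eta$ at the nodes. Bundles of type $\eta$ on $X_\pm$, rigidified along $S$, are the same as points of $\Bun_{G,N}(C_\pm,S)$~\cite{NY3}. So we have a $T^S$-torsor
$$
\bp:\Bun_{G,N}(C_-,S)\times\Bun_{G,N}(C_+,S)\longrightarrow\frB_0 .
$$

Let $I=(0,\delta)\subset D$ be a short ray, which we shrink as needed. Let $\cA_I$ be the horizontal sheaves on $\frB_I$, and $\cA_0$ the nilpotent sheaves on $\frB_0$. Nearby cycles $\psi=i^*j_*$ along the ray take $\cA_I$ to $\cA_0$~\cite[App.~B]{NY3}. On each chart, all horizontal sheaves are weakly constructible for one stratification. So $\psi:\cA_I\to\cA_0$ preserves limits and colimits, and has a left adjoint $\psi^L$. Set
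$$
\Psi=\bp^*\psi:\cA_I\longrightarrow\cA_-\otimes\cA_+ .
$$
Nearby cycles commute with Hecke functors away from the nodes. Hence $\Psi$ is linear over $\QCoh(\Loc(\Sigma_-)\times\Loc(\Sigma_+))$, and by rigidity so is its left adjoint $\Psi^L$.

Let $\frZ=\frL_-\times_\frY\frL_+$ be the open substack of $\Loc(X_t)$ where both halves are irreducible. By \ref{in:glc} and \ref{in:family}, localization gives adjoint functors
$$
\Psi^L:\cA_-^\irr\otimes\cA_+^\irr\rightleftarrows\QCoh(\frZ):\Psi .
$$

\subsection{The Kostant microstalk}

On $X_\pm$ consider the line bundle
$$
\cL_\pm=\omega_{C_\pm}^{-1/2}\Big((1-n/2)\sum_{x\in S} x\Big),
$$
where $x$ denotes the orbifold point, of degree $1/n$. Then $\cL_\pm^2\otimes\omega_{C_\pm}(S)=\cO(2\sum x)$ has a canonical section. The $T$-bundles $2\rho^\vee(\cL_-)$ and $2\rho^\vee(\cL_+^{-1})$ have type $\eta$. Multiplying the canonical sections by a sum $e$ of simple root vectors, respectively a sum $e'$ of negative simple root vectors, gives nilpotent Higgs bundles $\kappa_-$ and $\kappa_+$. Near a node their Higgs fields are $u^2e\,du/u$ and $v^2e'\,dv/v$. We choose rigidifications, and let $\kappa$ be the resulting point of $T^*\frB_0$.

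We will see that $\kappa_\pm$ are smooth points of the reduced nilpotent cones. Let $\Wh_\pm\in\cA_\pm$ corepresent the microstalks there. Call a local system {\em strongly regular} if each of its monodromies at $S$ has a maximal torus as centralizer.

\begin{prop}\label{p:rank}
Let $\sigma\in\frZ$.
\begin{enumerate}
\item After a fixed shift, $\Psi\cF_\sigma$ is constructible and perverse, and the space $\Hom(\Wh_-\boxtimes\Wh_+,\Psi\cF_\sigma)$ has dimension $|W|^{|S|}$.
\item Suppose $C_+$ has genus at least two and $\sigma$ is strongly regular. Under the torus monodromy of $\Wh_-$, this space is a sum of lines, one for each choice of $B^\vee$-reductions of $\sigma|_{\Sigma_-}$ near $S$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Horizontal transport is $t$-exact and linear for the spectral action. So the horizontal extension of $\cF_\sigma$ to the universal cover of a punctured disk restricts on each fiber to an eigensheaf as in \ref{in:glc}. Its direct image to the punctured disk is weakly constructible and perverse, and the nearby cycles of this direct image have $\psi\cF_\sigma$ as a summand. Thus $\psi\cF_\sigma$ is perverse~\cite[10.3.13]{KS}. It has finite-dimensional stalks, and its characteristic cycle is the limit as $t\to0$ of those on the fibers~\cite{Gi}. We compute this limit near $\kappa$.

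Let $\Higgs\to D$ be the relative cotangent stack of $\frB$. The Higgs bundle $\kappa$ has no infinitesimal automorphisms, because $\omega_{C_\pm}(S)$ has positive degree. By Serre duality, $\Higgs$ is smooth over $D$ at $\kappa$. The Hitchin base $\Hit$ is a vector bundle over $D$, and evaluation at the nodes $\Hit_0\to(\mathfrak t/\!/W)^S$ is a linear surjection. Residues at the nodes factor the Hitchin map of the special fiber as
$$
\Higgs_0\longrightarrow\Hit_0\times_{(\mathfrak t/\!/W)^S}\mathfrak t^S\longrightarrow\Hit_0 .
$$
The second map is finite flat of degree $|W|^{|S|}$, with one point over the origin.

The first map has a local section through $\kappa$. For the adjoint group, take the Kostant sections on $C_\pm$ twisted by $\omega_{C_\pm}(S)$. Their residues are regular, so a lift to $\mathfrak t$ determines a Borel subalgebra containing each of them. This section lifts locally to $G$, since the map of moduli stacks is \'etale. So the first map is smooth at $\kappa$. Consequently, near $\kappa$ the zero fiber of $\Higgs\to\Hit$ is flat over $D$, and its special fiber is a smooth Lagrangian with multiplicity $|W|^{|S|}$.

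We claim that Higgs fields $\varphi\,du/u$ near $\kappa$ with $t\ne0$ are everywhere regular. This is clear away from the nodes. Near a node, equivariance shows that the components of $\varphi$ of height $j>0$ and $-j$ have the form
$$
u^{2j}a+v^{n-2j}b,\qquad v^{2j}a'+u^{n-2j}b',
$$
with holomorphic coefficients. Take $n$ larger than four times the greatest height. Where $|u|\ge|v|$, the conjugate of $\varphi$ by $2\rho^\vee(u)^{-1}$ is then close to $e$, hence regular. The region $|v|\ge|u|$ is symmetric.

The Hitchin map is smooth on the everywhere regular locus. So by \ref{in:glc}, for $t\ne0$ the characteristic cycle near $\kappa$ is the fundamental cycle of the zero fiber. Its limit has multiplicity $|W|^{|S|}$ at $\kappa$.

(2) By (1), $\Psi^L(\Wh_-\boxtimes\Wh_+)$ is a vector bundle of rank $|W|^{|S|}$ on $\frZ$. By \ref{in:local}, it is a direct image from $\frZ\times_{(T^\vee/\!/W)^S}(T^\vee)^S$. Over the strongly regular locus this is an \'etale cover of degree $|W|^{|S|}$, and it suffices to show that it is connected over each component of $\frZ$.

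For this it suffices to find in each component a point whose monodromies at $S$ are regular unipotent modulo the center. Indeed, $\frZ\to(T^\vee/\!/W)^S$ is smooth at such a point. So the finite cover has a single point above it and is smooth there, and only one of its components can dominate.

The irreducible components of $\Loc(X_t)$ are distinguished by the obstruction class in $\pi_1(G^\vee)$~\cite{Li}. Work in the simply connected cover of $G^\vee$. On $\Sigma_-$, and on $\Sigma_+$ with one handle removed, compose a uniformizing representation into $\mathrm{SL}_2$ with the principal homomorphism. These are irreducible. Multiply the boundary monodromies of the second by central elements so that they match those of the first. Every element of a connected semisimple group is a commutator~\cite{Ree}, so we may give the last handle any central commutator. This realizes every obstruction class.
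\end{proof}

\subsection{Constant terms}

Let $P=MN_P$ be a proper parabolic subgroup. Let $\frB_P$ classify points of $\frB_0$ with a $P$-reduction on $X_-$. At a node, the $G$-bundle, the $P$-bundle and the induced $M$-bundle have the same torus of automorphisms. So the gluing data make sense for the $M$-bundle, and we obtain a diagram
$$
\frB_0\xleftarrow{\ p\ }\frB_P\xrightarrow{\ q\ }\frB_M .
$$
The map $q$ is smooth and of finite type, with contractible fibers.

\begin{lemma}\label{l:cusp}
Let $f$ be an admissible function on $\Loc(\Sigma_-)$ that acts invertibly on $\cF\in\cA_0$. Then $q_*p^!\cF=0$. Equivalently, $\Hom(p_!q^*\cG,\cF)=0$ for all $\cG\in\Sh(\frB_M)$.
\end{lemma}

\begin{proof}
Pull back along $\bp$ and take $!$-restrictions to points of the second factor. This reduces us to $\cF\in\cA_-$ and the analogous diagram for rigidified bundles on $X_-$. Write $\CT=q_*p^!$ with its usual shift. Its target is sheaves on a union of copies of $\Bun_{M,N\cap M}(C_-,S)$.

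We first show that $\CT(\cF)$ is nilpotent. As in~\cite{DG}, add a deep level structure at a point of $\Sigma_-$, and let $\GG_m$ act on it through a cocharacter with centralizer $M$ and attractor $P$. Over any bounded family of $M$-bundles the moduli stacks become smooth algebraic spaces, and the fixed locus and attractor classify $M$-bundles and $P$-bundles with level structure. (On the rigidifications we correct the action by a cocharacter of $T^S$, which is harmless since $\cF$ is monodromic.) By the contraction principle, the pullback of $\CT(\cF)$ is the functor $i^*p^!$ of Lemma~\ref{l:hyp}, in linearizing coordinates. That lemma says that an $M$-Higgs field in $\ssupp(\CT(\cF))$ lies in $\ssupp(\cF)$ when viewed as a $G$-Higgs field. So it is nilpotent, and \ref{in:action} applies to $\CT(\cF)$.

For $V\in\Rep((G^\vee)^J)$, the sheaf $\CT(H_V\cF)$ has a finite filtration with associated graded $H_{V|M^\vee}\CT(\cF)$, graded by the weights of $2\rho_G-2\rho_M$. It comes from stratifying the Hecke correspondence by the degree of the induced $P$-reduction, and from the description of restriction to $M^\vee$ in the Satake equivalence~\cite{MV}, \cite[\S5.3]{BD}. It is natural in $V$ and compatible with restriction to diagonals in $\Sigma_-^J$. By the previous paragraph its terms are locally constant along $\Sigma_-^J$, so it is preserved by monodromy.

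Write $f(\sigma)=\langle\xi,(\sigma(\gamma_j))_{j\in J}\,v\rangle$, where $v\in V$ and $\xi\in V^*$ are invariant under the diagonal $G^\vee$ and the $\gamma_j$ are loops. Then $f$ acts on $\cF$ by the composite of $v$, the monodromy of $H_V\cF$, and $\xi$. After applying $\CT$ these are filtered maps, so the composite may be computed in graded degree zero. There it is the action of the restriction of $f$ to $M^\vee$-local systems, which is zero. Since it is also invertible, $\CT(\cF)=0$.
\end{proof}

\section{Locality at the nodes}

Fix a faithful representation $V$ of $G^\vee$. For $x\in S$, let $Z_{V,x}^\pm$ be the central sheaves acting at $x$ on $\cA_\pm$. Parallel transport of $V$ across the neck at $x$ gives an isomorphism $Z^-_{V,x}*\Psi\simeq Z^+_{V,x}*\Psi$. This section is devoted to the following.

\begin{theorem}\label{thm:local}
There are objects and maps in $\cH^{\otimes S}\otimes\cH^{\otimes S}$
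$$
\cM,\qquad Z^-_{V,x}*\cM\xrightarrow{\ a^-_x\ }\cM_x\xleftarrow{\ a^+_x\ }Z^+_{V,x}*\cM\qquad(x\in S)
$$
such that the following hold on $\cA_-^\irr\otimes\cA_+^\irr$.
\begin{enumerate}
\item There is a $\QCoh(\frL_-\times\frL_+)$-linear isomorphism $\cM*-\simeq\Psi\Psi^L$.
\item The maps $a_x^\pm$ induce isomorphisms of functors, and $(a_x^+)^{-1}a_x^-$ corresponds under \textup{(1)} to parallel transport across the neck at $x$.
\end{enumerate}
\end{theorem}

We write $\Lambda:\Sh(\frB_0)\to\cA_0$ for the left adjoint to the inclusion. For an ind-sheaf $\cG$ on $\frB_I$, we write $\psi\cG\in\Sh(\frB_0)$ for the colimit of the nearby cycles of its terms.

\subsection{The spectral projector}

Let $A\subset X$ be the union over the nodes of small neighborhoods $\{|z|,|w|<r_0\}$. Over $I$, cover each of them by the two {\em slit annuli} $\arg z\ne0$ and $\arg z\ne\pi$. Complete this to a finite semialgebraic cover of $X_I$ by {\em thick disks}. By this we mean constant families of disks whose closures lie in larger such families in the smooth locus of $X\to D$. By Hardt's theorem, we may trivialize $X_I\to I$ compatibly with the cover.

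Let $\Omega$ be a member of the cover or $X_I$ itself. Call an ind-sheaf on $\frB_I\times_I\Omega$ {\em lisse} if it is pulled back from $\frB_I$ over each member of a finite semialgebraic open cover of the fiber of $\Omega$. Lisse objects are the local systems on this fiber with values in $\ISh(\frB_I)$. Their inclusion has a left adjoint $\mathsf l$, the integral transform whose kernel on $\Omega\times_I\Omega$ is the local system of chains on path spaces, shifted by $2$. For contractible $\Omega$ it is $\pr^*\pr_![2]$.

Let $H:\ISh(\frB_I)\to\ISh(\frB_I\times_I\Omega)$ be the Hecke functor for $V$. It has the left adjoint $H^L=\pr_!H_{V^*}[2]$. Set
$$
\sN_\Omega\cF=\mathrm{fib}(H\cF\to\mathsf lH\cF),\qquad
\sP_\Omega\cF=\mathrm{cone}(H^L\sN_\Omega\cF\to\cF),
$$
and call $\cF$ {\em $\Omega$-lisse} if $\sN_\Omega\cF=0$. We have
$$
\Hom(H^L\sN_\Omega\cF,\cF')\simeq\Hom(\sN_\Omega\cF,\sN_\Omega\cF').
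$$
So the fiber of $\cF\to\sP_\Omega\cF$ is left orthogonal to $\Omega$-lisse objects, and the map $\sN_\Omega\cF\to\sN_\Omega\sP_\Omega\cF$ is zero. Hence $\sP_\Omega^\infty=\colim_m\sP_\Omega^m$ is the reflection onto $\Omega$-lisse objects.

Write $\sP_X$ for the case $\Omega=X_I$. Let $\sP_\neck$ and $\sP_\thick$ be the composites of the $\sP_\Omega$ over the slit annuli and over the thick disks. Hecke functors commute with each other, so each $\sP_\Omega$ preserves $\Omega'$-lisse objects. Being lisse is a local condition, so uniqueness of reflections gives
\begin{equation}\label{eq:split}
\sP_X^\infty\simeq\sP_\thick^\infty\,\sP_\neck^\infty .
\end{equation}
All these functors fix horizontal sheaves.

\subsubsection{Test sheaves}
Let $\nu:U\to\frB$ be a smooth affine chart, and $B_r\subset U$ a small open ball around a point of $U_0$. Set
$$
\cG_0=\nu_!k_{B_r\cap U_0}\in\Sh(\frB_0),\qquad
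\cG=\colim_{r'<r}\nu_!k_{B_{r'}\cap U_I}\in\ISh(\frB_I).
$$
The objects $\Lambda\cG_0$ corepresent shifted stalks, so they generate $\cA_0$. By the Milnor fibration, $\cF=\psi^L\Lambda\cG_0$ corepresents sections of $\nu^!$ over $B_{r'}\cap U_t$, for $r'$ near $r$ and all $t$ in a short enough $I$. So there is a map $\cG\to\cF$ which, for each such $r'$ and on each fiber, is the reflection onto nilpotent sheaves.

\begin{prop}\label{p:neck}
The map $\Lambda\psi\sP_\neck^\infty\cG\to\psi\cF$ is an isomorphism. This remains true if we apply $\pr_!H$, for a slit annulus, before $\psi$ on both sides.
\end{prop}

\begin{proof}
We first show that $\sP_X^\infty\cG\to\cF$ is an isomorphism on each chart near $t=0$. The formula for $\sP_X$ makes sense for ordinary sheaves over all of $D\setminus0$. Let $\cR_m\in\Sh(U\times_{D\setminus0}\frB)$ be $\sP_X^m$ applied to the $!$-direct image of $k_U$ along the graph of $\nu$. Each $\cR_m$ is weakly constructible for an algebraic stratification on each chart. We claim that, for small $t$, so is $\cR=\colim\cR_m$.

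Choose an algebraic Whitney stratification of $U$ adapted to horizontal sheaves. Its strata are smooth over a small punctured disk. Let $O$ be a small ball in a stratum. For a horizontal sheaf, the costalks of its fiberwise restrictions at the points of $O$ form a local system on $O$. By \ref{in:family}, they are all corepresented by a single horizontal sheaf $\cF_O$. We get a map from $\cR|_{O\times_D\frB}$ to the pullback of $\cF_O$. It is an isomorphism over each point of $O$, since by \ref{in:action} the functor $\colim\sP_X^m$ on a fiber is the reflection onto nilpotent sheaves. This proves the claim.

By Lemma~\ref{l:colim}, $\cR$ is also the colimit of the $\cR_m$ as ind-sheaves. Integrating over $B_{r'}$ shows that the ind-sheaf $\sP_X^\infty\nu_!k_{B_{r'}\cap U_I}$ is the ordinary colimit, which is $\cF$.

By \eqref{eq:split}, it remains to show that $\Lambda\psi H^L\cG'=0$ whenever $\Omega$ is a thick disk and $\pr_!\cG'=0$. Extend $\cG'$ by zero to a larger family of disks, so that its support is proper over $\frB$. Nearby cycles commute with Hecke functors at smooth points and with proper direct image. So $\psi H^L\cG'\simeq H^L\psi\cG'$ and $\pr_!\psi\cG'=0$. For $\cF'\in\cA_0$, the sheaf $H\cF'$ on the disk has the form $\pr^!\cF''$. Hence $\Hom(H^L\psi\cG',\cF')=\Hom(\pr_!\psi\cG',\cF'')=0$.

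The last assertion follows in the same way, since $\pr_!H$ commutes with the functors $H^L\sN_\Omega$.
\end{proof}

\subsection{Local kernels}

Let $A'$ be a slightly larger version of $A$, and $\ell=z+w$. Given points $x_1,\dots,x_m$ in a fiber of $A'$, let $\sD$ be the relative Cartier divisor in $\frX$ defined near each node by $\ell\prod_i(\ell-\ell(x_i))=0$, where the product runs over the $x_i$ near that node. Let $\Hk$ be the ind-stack of tuples $(x_i,E,E',g)$, where $E,E'\in\frB$ and $g:E\to E'$ is an isomorphism off $\sD$. A sheaf $\cK$ on $\Hk$ defines an integral transform $\Phi_\cK$, by $*$-pullback from $E$, tensoring with $\cK$, and $!$-direct image to $E'$. For $\cK$ defined over $I$, there is a natural map
\begin{equation}\label{eq:lax}
\Phi_{\psi\cK}\circ\psi\longrightarrow\psi\circ\Phi_\cK .
\end{equation}

Restricting the data to the formal neighborhood of $\sD$ maps $\Hk$ to a local Hecke stack. By Beauville--Laszlo gluing, this map is smooth after the usual truncation of jets, so pullback along it commutes with $\psi$. All kernels below, and all maps between them, are pulled back from the local stack.

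Let $o$ be the section $(z,w)=(it^{n/2},-it^{n/2})$. It lies in both slit annuli, satisfies $\ell=0$, and tends to the node. Call a kernel over $I$ {\em standard} if it is a finite iterated extension of shifts of sheaves $\cS\otimes k_Z$. Here $\cS$ is a Satake sheaf at the points $x_i$, and $Z$ is a product of slit annuli, diagonals in their squares, and copies of $o$.

For a slit annulus $\Omega$, write $\omega$ for dualizing sheaves relative to $I$, and $\Delta$ for the diagonal of $\Omega^2$. The functor $\sP_\Omega$ has as kernel the pushout of
$$
\cS_{k}\otimes\omega_\Delta\longleftarrow\cS_{V^*\boxtimes V}\otimes\omega_\Delta\longrightarrow\cS_{V^*\boxtimes V}\otimes\omega_{\Omega^2},
$$
and its unit is induced by $k_{(o,o)}\to\omega_\Delta$. So $\sP_\neck^m=\Phi_{\cK_m}$ for standard kernels $\cK_m$. The transition maps are maps of kernels, once we place the extra points at $o$.

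For a kernel $\cK_0$ on the special fiber, let $\cK_0^{\mathit{mon}}$ be its convolution with the universal local system on the torus $T^S$ that changes the gluing of $E'$. Let $c(\cK_0)$ be the $!$-restriction of $\cK_0^{\mathit{mon}}$ to the locus where all the $x_i$ are nodes. This is an affine Hecke kernel: after rigidifying $E$ and $E'$, it becomes an object of $\cH^{\otimes S}\otimes\cH^{\otimes S}$.

\begin{lemma}\label{l:contract}
For standard $\cK$, there is an isomorphism $\Lambda\Phi_{\psi\cK}\simeq c(\psi\cK)*\Lambda$ of functors $\Sh(\frB_0)\to\cA_0$, natural in $\cK$.
\end{lemma}

\begin{proof}
Replacing $\psi\cK$ by $(\psi\cK)^{\mathit{mon}}$ does not change the left side. Stratify the special fiber according to which $x_i$ are nodes. By factorization, on each stratum $\psi(\cS\otimes k_Z)^{\mathit{mon}}$ is the convolution of two kernels. One is an affine Hecke kernel at the nodes. The other is a Satake sheaf at the remaining points, restricted to a subset of a power of $A_0$ that is conic for the scaling of $z$ and $w$.

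The right adjoints of both kinds of transform are limits of Hecke functors, and so preserve nilpotent sheaves. Hence $\Lambda\Phi_{\psi\cK}$ factors through $\Lambda$.

Now apply the transform to $\cF\in\cA_0$ without integrating over the $x_i$. By the same description and \ref{in:action}, the result is extended by zero from $A_0^m$, and is locally constant along the scaling orbits. So its $!$-direct image along $A_0^m$ is its $!$-restriction to the vertex~\cite[3.7.5]{KS}. This restriction commutes with convolution, since for monodromic sheaves we may replace $T$ by its compact form and make the convolution map proper. The result is $c(\psi\cK)*\cF$, which is already nilpotent.
\end{proof}

\subsection{The boundary}

The map $h:\Hk\to\frB\times_D\frB$ is not proper, so \eqref{eq:lax} need not be an isomorphism. Fix admissible functions $f_\pm$ on $\Loc(\Sigma_\pm)$, and set $f=f_-f_+$.

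\begin{prop}\label{p:bdry}
For a standard kernel $\cK$ and test sheaves $\cG_0,\cG$, the cone of $\Phi_{\psi\cK}\cG_0\to\psi\Phi_\cK\cG$ is left orthogonal to every object of $\cA_0$ on which $f$ is invertible.
\end{prop}

\begin{proof}
Nearby cycles commute with tensoring by $k_{B_{r'}}$ away from the sphere of radius $r'$. The discrepancy vanishes in the colimit over $r'$, and closed balls are compact. So $\psi\Phi_\cK\cG$ is the transform of $\cG_0$ by the kernel $\psi h_!\cK$, and we must study the cone of $h_!\psi\cK\to\psi h_!\cK$.

{\em Step 1: compactification.}
Let $\sV$ be an irreducible representation of $G$ with regular highest weight. The closure $\ol G$ of the image of $G$ in $\PP(\End\sV)$ is the wonderful compactification of the adjoint group~\cite{DP}. Replace $\Hk$ by the closed substack where $g$ is a section of $\cH om(\sV_E,\sV_{E'})(a\sD)$, with $a$ large enough that it supports $\cK$. Let $\Gamma_\pm$ be the linear scheme of fiberwise sections of
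$$
\cH om(\sV_E,\sV_{E'})(a\sD+bX_\mp).
$$
The line bundle $\cO(X_\mp)$ has negative degree on $X_\mp$. So if $E|_{X_\mp}$ and $E'|_{X_\mp}$ stay in bounded families and $b$ is large, every section on the special fiber vanishes on $X_\mp$. A nonzero section is therefore nonzero on $X_\pm$.

The isomorphism $g$ defines a map $\iota:\Hk\to\PP(\Gamma_-)\times\PP(\Gamma_+)$. Let $\ol\Hk$ be the reduced closure of the image of the locus $t\ne0$, and $(s_-,s_+)$ its tautological sections. Increasing $b$ does not change $\ol\Hk$. So it is globally defined, and proper over the stack of $(x_i,E,E')$.

Let $\partial_\pm\subset\ol\Hk_0$ be the closed locus where $s_\pm$ is not generically invertible on $X_\pm$. Near the complement of $\partial=\partial_-\cup\partial_+$, the closure in $\Hk$ of the locus $t\ne0$ is proper over $\ol\Hk$. To see this, use the valuative criterion. Since $G\to\mathrm{SL}(\sV)$ is finite, $g$ is integral at the generic point of $X_\pm$ exactly when its projective limit is invertible there. If this holds for both signs, $g$ extends over the complement of $\sD$ by normality. Hence the cone of $h_!\psi\cK\to\psi h_!\cK$ is the direct image of
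$$
\cK_\partial=(\psi\iota_!\cK)|_\partial .
$$

{\em Step 2: strata.}
We treat $\partial_-$. The same argument with the signs exchanged applies to $\partial_+\setminus\partial_-$.

At a point of $\partial_-$, the section $s_-$ lies generically in a boundary orbit of $\ol G$, indexed by a proper standard parabolic $P=MN_P$. The saturation of its image is the subbundle associated with $\sV^{N_P}$ for a unique $P$-reduction of $E'|_{X_-}$. Fixing $P$ and the degree $d$ of this subbundle gives a locally closed stratum $\partial_{P,d}$. After a finite bijective base change, the reductions on it form a family. The data $(x_i,E,s_-,s_+)$ refer to $E'$ only through its image in $\frB_M$. So $\partial_{P,d}$ is closed in a stack of the form $\frT\times_{\frB_M}\frB_P$.

{\em Step 3: $\cK_\partial$ is locally constant along the fibers of $q$.}
Fix a point $\xi$ of $\partial_{P,d}$, and a small analytic neighborhood $O$ of $\xi$ in a chart of $\ol\Hk$. Choose a small disk in $X_-\setminus A'$, with center $y$ and coordinate $\zeta$, on which $s_-(\xi)$ is nonzero and stays in its generic orbit. Extend it to a family of disks over $O$.

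The big cell of $\ol G$ is $N^-\times\ol T\times N$, where $\ol T$ is the affine space whose coordinates are the inverses of the simple roots. So, after shrinking, we may trivialize $E$ and $E'$ on the disks so that $s_-$ is a unit times a map $\tau$ to $\ol T\subset\End\sV$. For $\gamma\in N_P$, the conjugate $\gamma^\tau=\tau^{-1}\gamma\tau$ extends regularly to $\tau\in\ol T$. It satisfies $\gamma\tau=\tau\gamma^\tau$, and it equals $1$ on the orbit indexed by $P$.

Since $X_-\setminus y$ has affine coarse space, there is a finite-dimensional subspace $\mathfrak a\subset\mathfrak n_P[\zeta^{-1}]$ that surjects onto $H^1(X_-,(\mathfrak n_P)_{E'})$. Given a point of $O$ and $\gamma\in\exp\mathfrak a$, reglue $E'$ around $y$ by $\gamma$, and reglue $E$ by $\gamma^\tau$. By the identity above, $s_-$ is still regular at $y$, with the same expression in the new trivializations. So is $s_+$, which is a multiple of $s_-$ there. Nothing changes away from $y$.

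This regluing preserves the image of $\Hk$, and so defines a germ of a map
$$
\phi:\mathfrak a\times O\longrightarrow\ol\Hk
$$
over $D$. It identifies the pullback of $\iota$ with the constant family over $\mathfrak a$, compatibly with the maps to the local Hecke stack. Hence $\phi^*\iota_!\cK\simeq k_{\mathfrak a}\boxtimes\iota_!\cK$. The map $\phi$ restricts to the chart on $0\times O$, so it is smooth there and commutes with nearby cycles. Thus $\psi\iota_!\cK$ is constant along $\phi(\mathfrak a\times\xi)$.

At $\xi$ we have $\gamma^\tau=1$. So $\phi(-,\xi)$ fixes the point of $\frT$, and is a submersion to the fiber of $q$. This shows that the fiber lies in $\partial_{P,d}$, and proves the claim.

{\em Step 4: conclusion.}
The fibers of $q$ are contractible, so $\cK_\partial|_{\partial_{P,d}}$ is pulled back from $\frT$. By base change, its contribution to the cone has the form $p_!q^*(-)$, and Lemma~\ref{l:cusp} applies to it.

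It remains to assemble the strata by colimits and finite extensions. The bundle $E$ lies in a bounded family, namely the image of the chart. Exhaust the moduli of $E'|_{X_+}$ by open substacks of finite type. Over each of them, one value of $b$ serves for $s_-$, so $d$ is bounded below. For fixed $P$, the strata are then the graded pieces of an exhaustive increasing filtration by the open subsets $\{d\le d_0\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

For horizontal $\cF$ we have $\Phi_{\cK_m}\cF\simeq\cF$. So \eqref{eq:lax} and Lemma~\ref{l:contract} give maps $c(\psi\cK_m)*\psi\cF\to\psi\cF$, compatible in $m$. Set $\cM_0=\colim_m c(\psi\cK_m)$. Precomposing with the unit of adjunction, we obtain
\begin{equation}\label{eq:map}
\cM_0*-\longrightarrow\psi\psi^L .
\end{equation}
The construction involves only modifications inside $A'$, so it commutes with Hecke functors outside $A'$. These define the spectral action of $\Sigma_-\sqcup\Sigma_+$, so \eqref{eq:map} is linear for it.

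On a generator $\Lambda\cG_0$, the map \eqref{eq:map} is the composite
$$
\colim_m\Lambda\Phi_{\psi\cK_m}\cG_0\longrightarrow\colim_m\Lambda\psi\sP_\neck^m\cG\longrightarrow\psi\psi^L\Lambda\cG_0 .
$$
The second arrow is an isomorphism by Proposition~\ref{p:neck}. The first becomes one after inverting $f$, by Proposition~\ref{p:bdry}. Both sides of \eqref{eq:map} preserve colimits, so it is an isomorphism over the irreducible locus. Composing with $\bp^*$ and its left adjoint replaces $\cM_0$ by a shift $\cM$ of its rigidification. This proves (1).

For (2), let $\Omega$ be a slit annulus at $x$, and $\cT=\cS_V\otimes\omega_\Omega$. On horizontal sheaves, $\Phi_\cT$ is the Hecke functor for $V$ at any point of $\Omega$. Repeat the construction with the standard kernels $\cT*\cK_m$. We obtain $\cM_x$ and an isomorphism $\cM_x*-\simeq\Psi\Phi_\cT\Psi^L$ over the irreducible locus.

The slit annulus specializes to two slit disks $\Omega^\pm\subset C_\pm$. The kernels $\cT^\pm=\cS_V\otimes\omega_{\Omega^\pm}$ are the extensions by zero of the restrictions of $\psi\cT$ to them. So there are maps
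$$
\cT^\pm*\psi\cK_m\longrightarrow\psi\cT*\psi\cK_m\longrightarrow\psi(\cT*\cK_m).
$$
The functor $c$ commutes with convolution, and $c(\cT^\pm)$ is the nearby cycles sheaf $Z^\pm_{V,x}$. Applying $c$ and passing to the colimit defines $a^\pm_x$. By the naturality of \eqref{eq:lax}, these induce the isomorphisms $Z^\pm_{V,x}*\Psi\Psi^L\to\Psi\Phi_\cT\Psi^L$ given by including the two ends of $\Omega$. Their ratio is parallel transport along $\Omega$. \qed

\section{The tame correspondence}

We now prove Theorem~\ref{thm:main}. If $\Sigma$ has non-negative Euler characteristic, it has no irreducible local systems and there is nothing to prove. Otherwise take $C_-=C$, and take $C_+$ of genus at least two. Let $\cC$ be the category of Lemma~\ref{l:temp} for $(C_-,S)$.

\subsection{An Azumaya algebra}

\begin{prop}\label{p:az}
The object $\pi_\sharp\Wh_-$ generates $\cC$ over $\QCoh(\frL_-)$, and its endomorphisms form an Azumaya algebra on $\frL_-$.
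\end{prop}

\begin{proof}
The smooth map $\frZ\to\frL_-$ is surjective. Indeed, given boundary monodromies, send one handle of $\Sigma_+$ to generators of a Zariski dense subgroup, and use a second handle to satisfy the relation~\cite{Ree}. The assertion is local on $\frL_-$. So we may base change to affine varieties $R=R_{f_-}$ and $R_+=R_{f_+}$ for which
$$
Z=\frZ\times_{\frL_-\times\frL_+}(R\times R_+)
$$
surjects onto $R$. The variety $Z$ is smooth over $R$, and closed in $R\times R_+\times(G^\vee)^S$, where the last factor records parallel transport across the necks. Tensor products below are over $\cO(R)$.

Consider the functor
$$
\Theta:\cC_R\longrightarrow\QCoh(Z),\qquad\Theta(\cX)=\Psi^L(\pi^*\cX\boxtimes\Wh_+),
$$
with right adjoint $\Theta^R$. Let $\cX=\pi_\sharp\cX'$, where $\cX'$ corepresents a finite sum of microstalks that includes the one at $\kappa_-$. Such objects are compact and generate $\cC_R$. Set $\cB=\End(\cX)$ and $\cV=\Theta(\cX)$.

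The complex $\cV$ is perfect, and the dual of its fiber at $\sigma$ is
$$
\Hom(\cX'\boxtimes\Wh_+,\pi^*\pi_*\Psi\cF_\sigma).
$$
By Proposition~\ref{p:rank}(1) and the exactness of $\pi^*\pi_*$, this lies in one fixed degree. So after a shift, $\cV$ is a vector bundle. Over the dense strongly regular locus $\pi$ is \'etale, and the identity is a summand of $\pi^*\pi_*$. So $\cV$ has positive rank everywhere.

{\em Step 1: the consequence of locality.}
For $\cK\in\cH^{\otimes S}$, Lemma~\ref{l:temp} shows that the endofunctor $\pi_*(\cK*\pi^*-)$ of $\cC$ is tensoring with an object of $\QCoh(\frY)$, functorially in $\cK$. Pairing the $C_+$ factor of $\cM$ with $\Wh_+$ on both sides, Theorem~\ref{thm:local}(1) therefore gives a complex $\cE$ of $\cO(R)$-modules and an isomorphism
$$
\Theta^R\Theta\simeq\cE\otimes-.
$$
Functions on $R\times R_+$ act on the left side through endomorphisms of $\cE$.

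Likewise the $a_x^\pm$ give maps of complexes $V\otimes_k\cE\to\cE_x$ that become isomorphisms after tensoring with $\cX$. Since $\cV$ has positive rank, $\cX$ has nonzero fiber at every scheme-theoretic point of $R$. So these maps are isomorphisms. By Theorem~\ref{thm:local}(2), the matrix entries of parallel transport also act through endomorphisms of $\cE$. In summary, there is an isomorphism of $\cB$-bimodules
\begin{equation}\label{eq:bimod}
\End_Z(\cV)\simeq\cB\otimes\cE
\end{equation}
under which a set of algebra generators of $\cO(Z)$ acts through endomorphisms of $\cE$.

{\em Step 2: $\cB$ is perfect over $R$.}
Write $\cB$ as a filtered colimit of perfect complexes $\cB_j$. Choose $i$ so that the identity of $\cV$ lifts to a class $\epsilon\in H^0(\cB_i\otimes\cE)$. By \eqref{eq:bimod}, $H^*(\cB\otimes\cB_i\otimes\cE)$ is finitely generated over $\cO(Z)$, and the image of each $H^*(\cB_j\otimes\cB_i\otimes\cE)$ in it is a submodule. So for some $j$ this image is everything.

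Let $\cQ$ be the cone of $\cB_j\to\cB$, and let $\beta\in H^*(\cQ)$ come from $H^*(\cB)$. Then $\beta\otimes\epsilon=0$ in $H^*(\cQ\otimes\cB_i\otimes\cE)$. Apply the map $\cB_i\otimes\cE\to\End_Z(\cV)$, followed by the trace divided by the rank. We find $\beta\otimes1=0$ in $H^*(\cQ)\otimes\cO(Z)$, so $\beta=0$ by faithful flatness. Thus $H^*(\cB)$ is a quotient of $H^*(\cB_j)$. Since $R$ is smooth, $\cB$ is perfect.

{\em Step 3: the fibers of $\cB$.}
At a closed point $\sigma\in R$, the complex $\cB_\sigma\otimes_k\cE_\sigma\simeq\End(\cV|_{Z_\sigma})$ is nonzero and lies in degree zero. So each factor lies in a single degree, which is zero because $\cB_\sigma$ has a unit. Hence $\cB$ is a vector bundle.

Take the further fiber at a point $z\in Z_\sigma$. As $\cO(Z)$ acts through $\cE$, the bimodule $\End(\cV_z)$ is a nonzero sum of copies of $\cB_\sigma$. For a two-sided ideal $J\subset\cB_\sigma$, the corresponding sum of copies of $J$ equals both $J\cdot\End(\cV_z)$ and $\End(\cV_z)\cdot J$. It is thus a two-sided ideal of a matrix algebra. So $\cB_\sigma$ is simple, and $\cB$ is an Azumaya algebra.

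Finally, the idempotent of $\cB$ that cuts out $\pi_\sharp\Wh_-$ is nowhere zero, so it generates the unit ideal. Thus every generator $\cX$ is a summand of a sum of copies of $\pi_\sharp\Wh_-$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\wt\cB$ be the pullback of the algebra of Proposition~\ref{p:az} to the smooth stack
$$
\wt\frL=\frL_-\times_\frY\wt\frY=\Loc(C,S)^\irr .
$$
By Lemma~\ref{l:temp}, the category $\cA(C,S)^\irr$ is equivalent to $\wt\cB$-modules, linearly over $\QCoh(\wt\frL)$. It remains to split $\wt\cB$.

\'Etale locally on $\wt\frL$, we may identify $\wt\cB$-modules with quasi-coherent sheaves, and $\Wh_-$ with a perfect complex. Let $\wt\sigma\in\wt\frL$ be strongly regular, and extend its underlying local system to a point $\sigma\in\frZ$. The summand of $\Hom(\Wh_-\boxtimes\Wh_+,\Psi\cF_\sigma)$ indexed by $\wt\sigma$ is the complex of maps from the fiber of $\Wh_-$ at $\wt\sigma$ to some complex of vector spaces. By Proposition~\ref{p:rank}(2), it is a line. So that fiber has total dimension one.

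Strongly regular points are dense in $\wt\frL$, since $\wt\frL\to\wt\frY$ is smooth. So on each component of $\wt\frL$, one cohomology sheaf of $\Wh_-$ has generic rank one. Its reflexive hull is a $\wt\cB$-module that corresponds locally to a reflexive sheaf of rank one. As $\wt\frL$ is smooth, such a sheaf is a line bundle. Acting on this module gives the desired equivalence
$$
\QCoh(\Loc(C,S)^\irr)\xrightarrow{\ \sim\ }\cA(C,S)^\irr .
$$
\qed

\end{document}
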